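\documentclass[a4paper,10pt]{article}
\usepackage[left=3cm,top=2cm,bottom=2cm,right=2.2cm,includehead,includefoot]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\mmu}{\boldsymbol{\mu}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Gr}{\operatorname{Gr}}

\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{construction}[lemma]{Construction}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{problem}[lemma]{Problem}

\title{Foliations and the rational points \\ of moduli spaces of bounded global \textit{G}-shtukas}
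\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove the finiteness predicted by Lang's conjectures for moduli spaces of bounded global $G$-shtukas of high level. For separable characteristic places, a quasi-compact part of the moduli space has finitely many rational points. Over function fields of curves their heights satisfy an effective inequality of Vojta's type, and their number is bounded uniformly. For $GL_r$ and arbitrary characteristic places, special fibers included, the irreducible rational points lie up to twist on finitely many isogeny leaves.
\end{abstract}

\section*{Introduction}

A Shimura variety of high level is expected to have only finitely many rational points over each number field. Vojta's conjecture would moreover bound the heights of its algebraic points linearly in their logarithmic discriminants. Neither is known for Siegel modular varieties of genus at least two, since Faltings' theorem \cite{Fa} concerns integral points and gives no bound on heights. We prove statements of both kinds for moduli spaces of bounded global $G$-shtukas, without any hypothesis of properness or integrality.

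In characteristic $p$ finiteness cannot hold in every fiber. Neupert \cite{Ne} covered the Newton strata of the special fibers by products of Rapoport-Zink spaces and Igusa varieties and used this to study their cohomology; see Li-Huerta \cite{LH} for a recent form of this picture. The images of the Rapoport-Zink spaces are the isogeny leaves. They often contain rational curves, and they contain Frobenius orbits of rational points. We will see that for irreducible shtukas they are the only obstruction to finiteness.

To be precise, let $C$ be a smooth projective geometrically connected curve over $\Fq$ and $G$ a connected reductive group over $\Fq$. As in \cite{Ne}, let $\nabla_n^{\mmu}\mathcal{H}^1_N(C,G)$ be Varshavsky's stack \cite{Va} of global $G$-shtukas bounded by $\mmu$, with $n\geq 1$ characteristic places $c=(c_1,\ldots,c_n)$ and a full level structure along a finite subscheme $N\subset C$. Points of stacks are counted up to isomorphism.

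A $GL_r$-shtuka over a field $K$ is \emph{irreducible} if its generic fiber has no proper non-zero Frobenius-stable subspace. It can be \emph{twisted} by the multiples of a fixed divisor of degree one on $C$. Two shtukas lie on one \emph{isogeny leaf} if they differ by a modification supported on the Frobenius orbits of the $c_i$, cf.\ definition \ref{def:leaf}. Call the $c_i$ \emph{independent} if there is no relation $c_j=\mathrm{Frob}^e\circ c_i$ with $e\geq1$, where $i=j$ is allowed. This holds in the generic fiber, and it forces each leaf to be a single point.

\begin{maintheorem}
There is an explicit integer $N_0$, depending only on $C$, $r$ and $\mmu$, such that the following holds for $\nabla_n^{\mmu}\mathcal{H}^1_N(C,GL_r)$ whenever $\deg N\geq N_0$. \\
a) Let $K$ be a finitely generated field over $\Fq$ and $c\in(C\setminus N)^n(K)$. Up to twist, the irreducible $K$-points of the fiber over $c$ lie on finitely many isogeny leaves. If the $c_i$ are independent, there are only finitely many such points up to twist. \\
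b) Let $k$ be algebraically closed, $c\in(C\setminus N)^n(k)$, and $S^0$ a smooth connected $k$-curve of genus at most one, not necessarily proper. If a morphism from $S^0$ to the fiber over $c$ defines an irreducible shtuka over $k(S^0)$, then it maps $S^0(k)$ into a single isogeny leaf.
\end{maintheorem}

Note that one level serves all fields and all fibers. None of the level, the irreducibility and the leaves can be omitted, see remark \ref{rem:necessary}. A version of the Shafarevich conjecture follows in corollary \ref{cor:shaf}.

Call $c_i\in C(K)$ \emph{separable} if it makes $K$ a separable extension of $\Fq(C)$. For such places we can treat all reductive groups and all points, reducible or not.

\begin{maintheorem}
Let $\X$ be a quasi-compact open substack of $\nabla_n^{\mmu}\mathcal{H}^1(C,G)$ and $\X_N$ its preimage at level $N$. There are constants $N_0$ and $A$, and for $\deg N\geq N_0$ a morphism $\Psi$ from $\X_N$ to a Grassmannian, finite-to-one on each fiber over $C^n$, with the following properties. \\
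a) Let $K$ be finitely generated over $\Fq$ and let $c_1,\ldots,c_n\in C(K)$ be separable. Then the fiber of $\X_N$ over $c$ has finitely many $K$-points. \\
b) Let $S$ be a smooth projective connected curve of genus $g$ over an algebraically closed field $k$, and let $c_i:S\to C_k$ be non-constant separable morphisms. Every $k(S)$-point $x$ of the fiber over $c$ satisfies
\[h(\Psi(x))\leq A\cdot\Bigl(g+\sum\nolimits_i\deg c_i\Bigr),\]
where $h$ is the Weil height in the Pl\"ucker embedding. \\
c) The number of points in b) is finite. For fixed $\X_N$ it is bounded in terms of $g$ and the $\deg c_i$ alone.
\end{maintheorem}

The constants are explicit in terms of a faithful representation of $G$ and the resulting bounds on slopes and poles over $\X$. Part a) applies to the generic fiber over every finitely generated separable extension of the function field of $C^n$.

For non-isotrivial curves, finiteness and height bounds in characteristic $p$ go back to Samuel \cite{Sa} and Szpiro \cite{Sz}. Gillet and R\"ossler \cite{GR} study projective varieties with ample cotangent bundle, whereas our spaces need be neither proper nor smooth. The closest published result on shtukas known to us is Pink's isogeny theorem \cite{Pi}, which gives finiteness inside one isogeny class of semisimple $A$-motives in transcendence degree at most one. For special fibers, main theorem 1a) should be compared with a theorem of Bakker, Shankar and Tsimerman \cite{BST}: over a curve over a finite field, there are finitely many principally polarized abelian schemes of given dimension up to $p$-power isogeny. Their theorem concerns integral points. Here the places of bad reduction are unrestricted and $K$ has arbitrary transcendence degree.

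The proof is a descent on heights. The level structure maps the global sections of a shtuka into a constant vector space, and there the Frobenius of the shtuka simply raises coordinates to the $q$-th power. This defines a height without any reference to integral models, which is why bad reduction plays no role. We then expand generating sections in a basis of $K$ over $K^q$. The coefficients generate a canonical modification of the shtuka along the orbits of the $c_i$, and their heights are smaller by a factor $q$, up to a constant. After $e$ steps we have gained $q^e$, but we have also twisted by a divisor of degree linear in $e$. Undoing the twist costs only a polynomial in $e$, provided the level is high enough. For a suitable fixed $e$ the height is therefore halved.

That such expansions contract degrees is a classical idea. It underlies Christol's theorem \cite{Ch}, Anderson's trace formula \cite{An} and the work of Derksen and Masser \cite{DM}. Our modification is of the kind used for Blickle's minimal $\gamma$-sheaves \cite{Bl}, and Grassmannians attached to level structures are familiar from the construction of moduli of bundles.

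Section \ref{sec:shtukas} constructs the descent and controls its effect on Harder-Narasimhan slopes. Section \ref{sec:heights} shows that it contracts heights. The main theorems are deduced in sections \ref{sec:leaves} and \ref{sec:G}. We close with two things that we do not prove: main theorem 1a) for the leaves of a general group $G$, and the optimal value of $A$.

\section{Notations}

The following notations are used throughout:
\begin{itemize}
\item $\gamma$ is the genus of $C$, and $p$ is the characteristic of $\Fq$.
\item $K$ is a field containing $\Fq$, and $C_K=C\times_{\Fq}\operatorname{Spec}K$.
\item $\sigma:C_K\to C_K$ is the product of the identity of $C$ and the $q$-Frobenius of $K$. It is faithfully flat and a homeomorphism. For $c\in C(K)$ the point $\sigma^{-1}(c)$ is $\mathrm{Frob}\circ c\in C(K)$.
\item $N$ is an effective divisor on $C$. We put $\V=\Gamma(N,\OO_N)^r$ and $\V_K=\V\otimes_{\Fq}K$, with $\sigma$ acting on the second factor.
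\item $P$ is a divisor of degree one on $C$, not necessarily effective, with support disjoint from $N$. It exists by F.~K.~Schmidt's theorem and weak approximation.
\item $L_j=H^0(C,\OO(jP))$. For $j\geq2\gamma$ this space has no base points and dimension at most $j+1$. Its elements act on $\V$ by multiplication.
\item $\mu_{\min}$ and $\mu_{\max}$ are the extreme Harder-Narasimhan slopes of a vector bundle on $C_K$. Their difference is called its \emph{instability}.
\end{itemize}

Recall that $H^1(\E)=0$ if $\mu_{\min}(\E)>2\gamma-2$, and that $\E$ is globally generated if $\mu_{\min}(\E)>2\gamma-1$. A globally generated bundle satisfies $\mu_{\min}(\E)\geq0$ and $h^0(\E)\leq\deg\E+\operatorname{rk}\E$. Cohomology and Harder-Narasimhan filtrations commute with every extension of the ground field \cite[theorem 1.3.7]{HL}, and in particular with $\sigma^*$.

\section{Global shtukas over fields}\label{sec:shtukas}

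Until section \ref{subsec:G} the group is $GL_r$. We regard a shtuka as a lattice in its generic fiber and construct from it a canonical decreasing sequence of lattices.

\subsection{Lattices and isogeny leaves}

An \emph{isoshtuka} over $K$ is a finite-dimensional $K(C)$-vector space $M$ with an isomorphism $\varphi:\sigma^*M\to M$. Write $\tau:M\to M$ for the associated $\sigma$-linear map. A \emph{lattice} is a vector bundle $\E\subset M$ on $C_K$ with generic fiber $M$. Then $\tau\E:=\varphi(\sigma^*\E)$ is a lattice with the same slopes. By faithful flatness, $\tau$ commutes with intersections, and for every closed point $y$
\begin{equation}\label{eq:stalk}
(\tau\E)_y=(\tau\E')_y\iff\E_{\sigma(y)}=\E'_{\sigma(y)}.
\end{equation}

By a \emph{shtuka} we mean an isoshtuka together with a lattice $\E$. Its rank is $r$ unless stated otherwise. Suppose that $\tau\E=\E$ along $N_K$. A \emph{level structure} is then an isomorphism $\psi:\E|_{N_K}\to\V_K$ with $\psi\tau=\sigma\psi$. Every lattice which agrees with $\E$ along $N_K$ inherits it. This applies to the \emph{twists} $\E(jP)$, $j\in\mathbb{Z}$.

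Fix $c_1,\ldots,c_n\in(C\setminus N)(K)$, not necessarily distinct, and an integer $a\geq1$. Put
\[\Sigma=\{c_1,\ldots,c_n\},\qquad D=a\sum\nolimits_i[c_i],\qquad\delta=\deg D=an.\]

\begin{definition}
A shtuka $\E$ is admissible if $\E(-D)\subset\tau\E$. It is bounded by $D$ if $\E(-D)\subset\tau\E\subset\E(D)$.
\end{definition}

If $a$ is large enough in terms of $\mmu$, every point of $\nabla_n^{\mmu}\mathcal{H}^1_N(C,GL_r)$ over $c$ is bounded by $D$. Nothing else about $\mmu$ will be used.

\begin{definition}\label{def:leaf}
Let $\Sigma^\circ=\bigcup_{j\geq1}\sigma^j(\Sigma)\cap\bigcup_{j\geq0}\sigma^{-j}(\Sigma)$. Two shtukas bounded by $D$ with level structures lie on the same isogeny leaf if some isomorphism of their isoshtukas identifies the lattices outside $\Sigma^\circ$ and respects the level structures.
\end{definition}

The set $\Sigma^\circ$ is finite and disjoint from $N_K$. It is empty exactly when the $c_i$ are independent. In a special fiber over an algebraically closed field, it consists of all points above the closed points of $C$ underlying the $c_i$. A leaf is then the set of all bounded modifications of one shtuka at these places, as in the uniformization morphism of \cite[section 5.1]{Ne}.

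\begin{lemma}\label{lem:leaf}
Let $\E,\E'\subset M$ be bounded by $D$. If they agree outside $\bigcup_{j\in\mathbb{Z}}\sigma^j(\Sigma)$, then they agree outside $\Sigma^\circ$.
\end{lemma}

\begin{proof}
For $z\notin\Sigma$, the lattices agree at $z$ if and only if they agree at $\sigma(z)$, by \eqref{eq:stalk}. Suppose that they differ at $y\notin\Sigma^\circ$. The orbit of $y$ meets $\Sigma$, so it is infinite, because a finite orbit meeting $\Sigma$ lies in $\Sigma^\circ$. Moreover $\Sigma$ contains no $\sigma^j(y)$ with $j\geq0$, or it contains no $\sigma^{-j}(y)$ with $j\geq1$. In either case the lattices differ at infinitely many points, which is impossible.
\end{proof}

\begin{lemma}\label{lem:invariants}
A lattice $\F$ in an isoshtuka of any rank has at most $q^{h^0(\F)}$ global sections fixed by $\tau$. In particular a shtuka has a finite automorphism group.
\end{lemma}

\begin{proof}
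Take a shortest $K$-linear relation between fixed sections, normalized to have one coefficient $1$. Applying $\tau$ and subtracting shows that its coefficients lie in $\Fq$. So fixed sections which are independent over $\Fq$ are independent over $K$. For the last assertion take $\F=\E\otimes\E^\vee$.
\end{proof}

\subsection{Frobenius descent of lattices}

\begin{construction}
Let $\E$ be admissible. The lattices $\F$ with $\E(-D)\subset\tau\F$ are closed under intersection and have degree at least $\deg\E-r\delta$. So there is a smallest one, which we denote by $\E^\flat$. It is contained in $\E$, and it is admissible because
\[\E^\flat(-D)\subset\E(-D)\subset\tau\E^\flat.\]
The lattices $\E_0=\E$ and $\E_{\nu+1}=\E_\nu^\flat$ are the \emph{descendants} of $\E$. Their formation commutes with twists.
\end{construction}

\begin{lemma}\label{lem:descent}
Let $\E$ be admissible. \\
a) Let $T$ be a set of closed points with $\sigma(T)=T$ and $T\cap\Sigma=\emptyset$, along which $\tau\E=\E$. Then all descendants agree with $\E$ along $T$. In particular they inherit level structures. \\
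b) Suppose that $\E(-D)$ is generated by a set of global sections $x$. For each $x$ choose a basis $(u_j)$ of $K$ over $K^q$. Then $x=\sum_ju_j\tau(x_j)$ with unique $x_j\in H^0(\E)$, and all these $x_j$ together generate $\E^\flat$. \\
c) The formation of $\E^\flat$ commutes with finite separable extensions of $K$.
\end{lemma}

\begin{proof}
a) The outer terms of $\E(-D)\subset\tau\E^\flat\subset\tau\E$ agree along $T$. Now use \eqref{eq:stalk} and induction.

b) For every lattice $\F$, flat base change gives
\[H^0(\tau\F)=K\otimes_{\sigma,K}H^0(\F)=\bigoplus\nolimits_ju_j\,\tau(H^0(\F)).\]
For $\F=\E$ this yields the $x_j$, and for $\F=\E^\flat$ it shows that they are sections of $\E^\flat$. The subsheaf $\F'$ which they generate satisfies $\E(-D)\subset\tau\F'$. Hence it is a lattice, and it equals $\E^\flat$ by minimality.

c) After a twist, $\E(-D)$ is globally generated. If $K'/K$ is finite separable, a basis of $K$ over $K^q$ is a basis of $K'$ over $K'^q$. So the claim follows from b).
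\end{proof}

\subsection{Slopes of the descendants}

The height estimates will require all descendants to have bounded instability. We prove this in two situations.

\begin{lemma}\label{lem:irreducible}
An admissible lattice $\E$ in an irreducible isoshtuka has instability at most $(r-1)\delta$.
\end{lemma}

\begin{proof}
Otherwise some step $0\neq\F\neq\E$ of the Harder-Narasimhan filtration satisfies $\mu_{\min}(\F)-\delta>\mu_{\max}(\E/\F)$. Then the map $\F(-D)\to\tau\E/\tau\F\cong\sigma^*(\E/\F)$ vanishes. So $\F$ and $\tau\F$ have the same generic fiber, contrary to irreducibility.
\end{proof}

\begin{lemma}\label{lem:separable}
Let $\E$ be bounded by $D$ and let all $c_i$ be separable. Put $d=2\delta$ and $D'=\sum_{j=0}^{d-1}\sigma^{j*}D$. \\
a) There is an effective divisor $Z$ of degree at most $4\delta^3$ with $\E(-Z)\subset\E_\nu\subset\E$ for all $\nu$. \\
b) For all $\nu$ we have $\E=\E_\nu+(\tau^d\E_\nu)(-D')$.
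\end{lemma}

\begin{proof}
a) Let $t\in\Fq(C)$ be a separating function, $c\in\Sigma$ and $\theta=c^*t$. Separability means $\theta\notin K^p$. For $j\geq0$, the residue field extension of the point $\sigma^j(c)$ is isomorphic to $K^{q^j}(\theta)/K^{q^j}$, so this point has degree $q^j$. Hence the points $\sigma^j(c)$ with $c\in\Sigma$ and $j\geq0$ are pairwise distinct. As $\sigma^*$ preserves degrees, $\sigma^*[\sigma^{j+1}(c)]=q[\sigma^j(c)]$. Define
\[Z=\sum_{c\in\Sigma}\;\sum_{j\geq1}\lfloor d/q^j\rfloor\,[\sigma^j(c)].\]
Only $j\leq d$ contribute, so $\deg Z\leq\delta d^2=4\delta^3$.

Assume inductively that $\E(-Z)\subset\E_\nu$. Then
\[\tau\E_{\nu+1}\supset\E(-Z-D)\supset(\tau\E)(-Z-2D).\]
Let $Y$ be the divisor defined by the annihilator of $\E/\E_{\nu+1}$. By flatness, the annihilator of $\tau\E/\tau\E_{\nu+1}$ defines $\sigma^*Y$, so $\sigma^*Y\leq Z+2D$. The right-hand side is supported on the points $\sigma^j(c)$ with $j\geq0$, with multiplicities at most $d/q^j$. Thus $Y$ is supported on the points $\sigma^{j+1}(c)$, with multiplicities at most $d/q^{j+1}$. This means $Y\leq Z$.

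b) We have $\E(-D')\subset\tau^d\E\subset\E(D')$, so both summands lie in $\E$. The first agrees with $\E$ outside $Z$. The second agrees with $\E$ outside $D'$ and $\sigma^{d*}Z$, and these two divisors are supported on $K$-rational points. Since $Z$ contains no $K$-rational point, the sum is $\E$.
\end{proof}

\section{Heights}\label{sec:heights}

We now attach a height to a shtuka with level structure and compare it with the heights of its descendants. Whenever heights occur, $K$ is of one of two types:
\begin{itemize}
\item[(F)] $K$ is finitely generated over $\Fq$. We fix a normal projective model $S$, and an ample line bundle by which degrees of Weil divisors are measured.
\item[(C)] $K=k(S)$ for a smooth projective connected curve $S$ of genus $g$ over an algebraically closed field $k\supset\Fq$.
\end{itemize}

\subsection{Heights of vectors and subspaces}

For $0\neq w\in K^s$ let $\Delta(w)=\sum_v\max_i(-v(w_i))\,[v]$, where $v$ runs over the prime divisors of $S$. The height $h(w)=\deg\Delta(w)$ is a non-negative integer and depends only on the line $Kw$. We put $h(0)=0$. The height of a subspace is that of the exterior product of a basis. Heights are invariant under $GL_s(\Fq)$, so they are defined in $U\otimes K$ for every finite-dimensional $\Fq$-vector space $U$. The next lemma is standard.

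\begin{lemma}\label{lem:heights}
a) $h(W+W')+h(W\cap W')\leq h(W)+h(W')$. \\
b) If $\lambda$ is a linear map defined over $\Fq$, then $h(\lambda W)\leq h(W)$ and $h(\lambda^{-1}W)\leq h(W)$. \\
c) $W$ has a basis of vectors of height at most $h(W)$. \\
d) $h(\sigma w)=q\,h(w)$ and $h(w\otimes w')\leq h(w)+h(w')$. \\
e) In case (F), only finitely many subspaces of $K^s$ have height below a given bound.
\end{lemma}

\begin{proof}
We have $h(W)=-\deg\mathcal{W}$ for the saturated subsheaf $\mathcal{W}\subset\OO_S^s$ with generic fiber $W$. Saturation does not decrease degrees, so a) follows from the exact sequence
\[0\to\mathcal{W}\cap\mathcal{W}'\to\mathcal{W}\oplus\mathcal{W}'\to\mathcal{W}+\mathcal{W}'\to0.\]
Part b) follows from a), since $h(\lambda W)=h(W+\ker\lambda)$ and $h(\lambda^{-1}W)=h(W\cap\operatorname{im}\lambda)$. For c) take the basis in reduced echelon form, whose non-zero entries are Pl\"ucker coordinates up to sign. Part d) is immediate. For e), a quotient of two coordinates of $w$ has polar divisor of degree at most $h(w)$. A projective variety over a finite field has finitely many effective divisors of bounded degree, and each has a finite Riemann-Roch space.
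\end{proof}

\begin{lemma}\label{lem:cartier}
There is an integer $\kappa\geq0$, depending only on the polarized model $S$, with the following property. For every $w\in K^s$ there is a basis $(u_j)$ of $K$ over $K^q$ such that the vectors $w_j\in K^s$ defined by $w=\sum_ju_j\,\sigma(w_j)$ satisfy
\[h(w_j)\leq h(w)/q+\kappa.\]
In case (C) one can take $\kappa=2g$.
\end{lemma}

\begin{proof}
Let $F$ be the absolute $q$-Frobenius of $S$, which is finite. By duality, choosing $(u_j)$ amounts to choosing a basis $(\lambda_j)$ of the $K$-linear forms $F_*K\to K$. One then gets $w_j$ by applying $\lambda_j$ to the coordinates of $w$. We may assume $w\neq0$. Its coordinates are sections of $\OO(\Delta)$ for $\Delta=\Delta(w)$.

Case (C). Choose a divisor $\Delta'$ of degree $\lfloor h(w)/q\rfloor+2g$. Let $\mathcal{B}=(F_*\OO(\Delta))^\vee\otimes\OO(\Delta')$. For a point $y\in S(k)$, Serre duality and the projection formula give
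\[H^1(\mathcal{B}(-y))^\vee\cong H^0\bigl(\OO(\Delta)\otimes\omega_S(y-\Delta')^{\otimes q}\bigr).\]
The line bundle on the right has degree $h(w)-q(\lfloor h(w)/q\rfloor+1)<0$. So $\mathcal{B}$ is globally generated, and we can choose the $\lambda_j$ among its global sections. The coordinates of $w_j$ are then sections of $\OO(\Delta')$, so $h(w_j)\leq\deg\Delta'$.

Case (F). The class group of Weil divisors of $S$ is finitely generated \cite{Ka}. Choose a finite set of divisors $R$ representing it modulo $q$, and fix any basis $(\lambda_j^0)$. As $F_*\OO(R)$ is coherent, there is a divisor $R'$ with $\lambda_j^0(F_*\OO(R))\subset\OO(R')$ for all $j$ and all these $R$. Write $\Delta+\operatorname{div}(u)=q\Delta'+R$ with $u\in K^\times$, and put $\lambda_j(x)=\lambda_j^0(x/u)$. Using $\lambda_j^0(y^qx)=y\lambda_j^0(x)$ at each prime divisor, we see that the coordinates of $w_j$ are sections of $\OO(\Delta'+R')$. Hence $w_j=0$ or
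\[h(w_j)\leq\frac{h(w)-\deg R}{q}+\deg R'.\qedhere\]
\end{proof}

\subsection{Shtukas as points of a Grassmannian}

For a shtuka $\F$ with level structure $\psi$ put
\[V(\F)=\psi\bigl(H^0(\F)\bigr)\subset\V_K.\]
Note that $\psi$ is injective on $H^0(\F)$ if $\mu_{\max}(\F)<\deg N$.

In this subsection $m\geq\max(2\gamma+1,\delta)$ is an integer with $\deg N>8rm$, and $l=3rm$. We use the following observation twice. Suppose that $\mu_{\max}(\F)\leq m$ and that a subspace $W\subset H^0(\F)$ generates $\F$. The kernel $\K$ of $W\otimes\OO\to\F$ has non-positive slopes and degree at least $-rm$. So its slopes are at least $-rm$, and
\begin{equation}\label{eq:kernel}
\K(lP)\text{ is globally generated and }H^1(\K(lP))=0.
\end{equation}

\begin{lemma}\label{lem:reconstruct}
Let $K$ be any field over $\Fq$. Let $\E$ be an admissible, globally generated shtuka with level structure and $\mu_{\max}(\E)\leq m$. Then $D$ and $V(\E)$ determine $(\E,\varphi,\psi)$ up to isomorphism. If the $c_i$ and $V(\E)$ are defined over a subfield $K_0\supset\Fq$, then so is $(\E,\varphi,\psi)$.
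\end{lemma}

\begin{proof}
The map $\psi$ is injective on $H^0(\E)$ and on $H^0(\E(lP))$. Identify $W=H^0(\E)$ with $V=V(\E)$. Then $H^0(\K(lP))$ is the kernel of the multiplication map $V\otimes L_l\to\V_K$. By \eqref{eq:kernel} this kernel determines $\K\subset V\otimes\OO$, and hence $\E$. The level structure is induced by $V\otimes\OO_N\to\V_K$.

It remains to recover $\varphi^{-1}:\E(-D)\to\sigma^*\E$. Its restriction to $N_K$ is $(\sigma^*\psi)^{-1}\psi$. Two homomorphisms with this restriction differ by a map $\E(-D)\to(\sigma^*\E)(-N)$, which vanishes because $-\delta>m-\deg N$. So $\varphi^{-1}$ is the unique solution of a system of linear equations. All these constructions commute with field extensions, which gives the last assertion.
\end{proof}

\begin{definition}
A lattice with level structure $\psi$ is generated in height $H$ if it is generated by global sections $s$ with $h(\psi(s))\leq H$.
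\end{definition}

\begin{lemma}\label{lem:twist}
Let $\F$ be generated in height $H$, with $\mu_{\max}(\F)\leq m$. Then for $|j|\leq m$
\[h\bigl(V(\F(jP))\bigr)\leq40(rm)^3H.\]
\end{lemma}

\begin{proof}
Let $W$ be the span of the given generators. Its dimension is at most $\deg\F+r\leq2rm$, so $h(\psi(W))\leq2rmH$ by lemma \ref{lem:heights}a). By \eqref{eq:kernel} the map $W\otimes L_l\to H^0(\F(lP))$ is surjective. So $V':=V(\F(lP))$ is the sum of the spaces $f\cdot\psi(W)$, where $f$ runs over a basis of $L_l$. There are at most $4rm$ of them, and lemma \ref{lem:heights}a), b) gives
\[h(V')\leq8(rm)^2H.\]

Let $(f_i)$ be a basis of $L_{l-j}$. It has no base points and at most $5rm$ elements. By lemma \ref{lem:heights}a), b) again, it suffices to show that
\[V(\F(jP))=\{v\in\V_K\mid f_iv\in V'\text{ for all }i\}.\]
The inclusion $\subset$ is clear. Conversely suppose $f_iv=\psi(s_i)$ with $s_i\in H^0(\F(lP))$. Then $f_{i'}s_i-f_is_{i'}$ is a section of $\F((2l-j)P-N)$. All slopes of this bundle are at most $2m+6rm-\deg N<0$, so the section vanishes. Hence $s=s_i/f_i$ is independent of $i$. As the $f_i$ have no base points, $s$ lies in $H^0(\F(jP))$. Finally $f_i(v-\psi(s))=0$ for all $i$, and the $f_i$ generate the unit ideal of $\OO_N$. So $v=\psi(s)$.
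\end{proof}

\subsection{The descent contracts heights}

For $c\in C(K)$ let $h(c)$ be the height of the hyperplane $H^0(\OO((2\gamma+1)P-[c]))$ in $L_{2\gamma+1}\otimes K$. In case (C) it equals $(2\gamma+1)\deg c$, where $\deg c$ is the degree of the map $S\to C_k$, taken to be zero if the map is constant. Put
\[b=(2\gamma+1)\delta,\qquad h(D)=a\sum\nolimits_ih(c_i),\qquad B=h(D)+2\kappa.\]
Each $\OO((2\gamma+1)P-[c_i])$ is globally generated. Multiplying sections and using lemma \ref{lem:heights}b)--d), we obtain:
\begin{equation}\label{eq:eta}
\OO(bP-D)\text{ is generated by elements }\eta\in L_b\otimes K\text{ with }h(\eta)\leq h(D).
\end{equation}

\begin{proposition}\label{prop:step}
Let $\E$ be admissible and generated in height $H$. Then $\E_\nu(\nu bP)$ is generated in height $H/q^\nu+B$ for every $\nu\geq0$.
\end{proposition}

\begin{proof}
Let $s$ run over the given generators of $\E$ and $\eta$ over those in \eqref{eq:eta}. The products $x=\eta s$ generate $\E(bP-D)$. The multiplication $L_b\otimes\V\to\V$ is defined over $\Fq$, so $h(\psi(x))\leq H+h(D)$.

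For each $x$ take the basis $(u_j)$ which lemma \ref{lem:cartier} attaches to $\psi(x)$. Apply lemma \ref{lem:descent}b) to $\E(bP)$. It gives expansions $x=\sum_ju_j\tau(x_j)$ such that the $x_j$ generate $\E^\flat(bP)$. Since $\psi(x)=\sum_ju_j\,\sigma(\psi(x_j))$, we get
\[h(\psi(x_j))\leq\frac{H+h(D)}{q}+\kappa.\]
Now iterate. The constant terms add up to at most $\frac{q}{q-1}\bigl(h(D)/q+\kappa\bigr)\leq B$.
\end{proof}

Let $\E^\natural$ be the unique twist of $\E$ with $2\gamma\leq\mu_{\min}(\E^\natural)<2\gamma+1$. It is globally generated. Define the height of $\E$ as
\[\hgt(\E)=h\bigl(V(\E^\natural)\bigr).\]
Given an integer $\beta\geq0$, let $e\geq1$ be the smallest integer such that
\begin{equation}\label{eq:constants}
q^e\geq80(rm)^3\qquad\text{for}\qquad m=2\gamma+1+\beta+eb.
\end{equation}
It exists because $m$ is linear in $e$. The numbers $e$ and $m$ depend only on $q,\gamma,r,\delta,\beta$.

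\begin{theorem}\label{thm:contraction}
Let $\deg N>8rm$. Let $\E$ be an admissible shtuka with level structure, all of whose descendants have instability at most $\beta$. Then for all sufficiently large multiples $\nu$ of $e$
\[\hgt(\E_\nu)\leq80(rm)^3B.\]
\end{theorem}

\begin{proof}
We may assume $\E=\E^\natural$. Then $\psi$ is injective on $H^0(\E)$, so $\E$ is generated in height $\hgt(\E)$ by lemma \ref{lem:heights}c). By proposition \ref{prop:step}, $\F=\E_e(ebP)$ is generated in height $\hgt(\E)/q^e+B$. As $\F$ is globally generated and contained in $\E(ebP)$, its slopes lie in $[0,m]$. Hence $\E_e^\natural=\F(jP)$ with $|j|\leq m$, and lemma \ref{lem:twist} yields
\[\hgt(\E_e)\leq40(rm)^3\left(\frac{\hgt(\E)}{q^e}+B\right)\leq\frac12\hgt(\E)+40(rm)^3B.\]
The same argument applies to each descendant. So $\hgt(\E_{ie})\leq2^{-i}\hgt(\E)+80(rm)^3B$ for all $i$. Since heights and $B$ are integers, the theorem follows.
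\end{proof}

\section{Rational points and isogeny leaves}\label{sec:leaves}

This section proves main theorem 1. We take $\beta=(r-1)\delta$ in \eqref{eq:constants} and assume $\deg N\geq N_0:=8rm+1$. By lemma \ref{lem:irreducible}, theorem \ref{thm:contraction} applies to every irreducible admissible shtuka with level structure.

\subsection{Finitely generated fields}

\begin{theorem}\label{thm:leaves}
Let $K$ be finitely generated over $\Fq$. Up to twist, the irreducible shtukas over $K$ which are bounded by $D$ and carry a level structure lie on finitely many isogeny leaves.
\end{theorem}

\begin{proof}
For each such $\E$ choose a descendant $\E_\nu$ of height at most $80(rm)^3B$. By lemma \ref{lem:heights}e) there are finitely many possibilities for $V(\E_\nu^\natural)$. By lemma \ref{lem:reconstruct} the same holds for $\E_\nu^\natural$ with its level structure.

Suppose that $\E$ and $\E'$ lead to the same possibility. After twisting $\E'$, we can identify their isoshtukas so that the chosen descendants and the level structures coincide. By lemma \ref{lem:descent}a), both $\E$ and $\E'$ agree with this common descendant outside the orbits of $\Sigma$. By lemma \ref{lem:leaf} they lie on the same leaf.
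\end{proof}

This is main theorem 1a), since $\Sigma^\circ$ is empty for independent places.

\begin{corollary}\label{cor:shaf}
Let $K$ be finitely generated over $\Fq$ and $K'/K$ a finite Galois extension. Consider the irreducible shtukas over $K$ which are bounded by $D$ and acquire a level structure over $K'$. There are finitely many of them up to twists and modifications at $\Sigma^\circ$.
\end{corollary}

\begin{proof}
By lemma \ref{lem:descent}c), the descendants of $\E_{K'}$ are the base changes of those of $\E$. So their instability is at most $\beta$, even if $\E_{K'}$ is reducible. As before, some $(\E_\nu^\natural)_{K'}$ belongs to a fixed finite list. Each shtuka in the list has finitely many $K$-forms split by $K'$, as its automorphism group is finite by lemma \ref{lem:invariants}. Conclude again by lemmas \ref{lem:descent}a) and \ref{lem:leaf}.
\end{proof}

A global function field has finitely many separable extensions of bounded degree and discriminant. For such $K$ it is therefore enough to bound the discriminant of the field over which the level structures are defined.

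\begin{remark}\label{rem:necessary}
i) Some level is needed, as the $j$-line of Drinfeld modules of rank two shows. \\
ii) The leaves are needed. If the $c_i$ lie in $C(\Fq)$, then all Frobenius pullbacks of a shtuka lie in the same fiber and on the same leaf. For a non-constant point there are infinitely many of them. \\
iii) Irreducibility is needed. Take $C=\mathbb{P}^1$ with characteristic places $\infty$ and a transcendental $\theta$, and let $N$ be defined by $\mathfrak{n}\in\Fq[t]$. For $u\in K$ put $\tau e_1=e_1$ and $\tau e_2=(t-\theta)e_2+ue_1$. Replacing $e_2$ by $e_2+fe_1$ with $f\in K[t]$ adds $\sigma(f)-(t-\theta)f$ to $u$. So these extensions form the group $K$, with $t$ acting by the Carlitz polynomial $u\mapsto\theta u+u^q$. If $K$ contains the Carlitz $\mathfrak{n}$-torsion, the infinitely many multiples of $\mathfrak{n}$ in this module admit level structures. Two of them are isomorphic over $\mathbb{A}^1_K$ only if they differ by a factor in $\Fq^\times$.
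\end{remark}

\subsection{Rational and elliptic curves}

\begin{theorem}
Let $k$ be algebraically closed and $c_i\in(C\setminus N)(k)$. Let $S^0$ be a dense open subset of a smooth projective connected $k$-curve $S$ of genus $g\leq1$. Consider a family over $S^0$ of shtukas bounded by $D$ with level structure, whose generic member $\E$ is irreducible. Then all members over $S^0(k)$ lie on one isogeny leaf.
\end{theorem}

\begin{proof}
We are in case (C) with $h(D)=0$, so $B=4g$. We claim that some descendant has height zero. For $g=0$ this is theorem \ref{thm:contraction}. For $g=1$ choose a prime $\ell\neq p$ with $\ell^2>320(rm)^3$, and pull $\E$ back along the multiplication by $\ell$ on $S$. This commutes with the descent by lemma \ref{lem:descent}c), preserves slopes and multiplies heights by $\ell^2$. Theorem \ref{thm:contraction} for the pullback gives $\ell^2\hgt(\E_\nu)\leq320(rm)^3$ for suitable $\nu$, which proves the claim.

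A subspace of height zero is defined over $k$. By lemma \ref{lem:reconstruct}, $\E_\nu$ is the base change of a shtuka $(\F,\varphi_0)$ with level structure over $k$. The inclusion $\alpha:\F_K\to\E$ is an isomorphism outside a finite subset $T$ of the orbits of $\Sigma$. These orbits lie in $C(k)$.

Regard $\alpha$ as a rational map between vector bundles on the surface $(C_k\setminus T)\times_kS^0$. Let $\xi$ be the generic point of the fiber over a point of $S^0(k)$, and let $o$ be the least valuation at $\xi$ of a matrix entry of $\alpha$. Both $\varphi$ and $\varphi_0$ are isomorphisms at $\xi$, and $\alpha=\varphi\circ\sigma^*\alpha\circ\varphi_0^{-1}$. Hence $o=qo$, so $o=0$. The same holds for $\alpha^{-1}$. Thus $\alpha$ is an isomorphism in codimension one, and therefore on the whole surface.

Consequently every member over $S^0(k)$ is isomorphic to $\F$ outside $T$, compatibly with Frobenius and level structure. Lemma \ref{lem:leaf} finishes the proof.
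\end{proof}

This is main theorem 1b).

\section{Separable characteristic places}\label{sec:G}

For separable places a shtuka can be rebuilt from any of its descendants, so we can bound the height of the shtuka itself. This bound passes to arbitrary reductive groups and gives main theorem 2.

\subsection{The height inequality}

Fix an integer $m_1\geq2\gamma$. Take $\beta=m_1+4\delta^3$ in \eqref{eq:constants}, and put
\[d=2\delta,\qquad m'=m+db,\qquad A'=40(rm')^3q^d\bigl(80(rm)^3+1\bigr).\]
From now on we assume $\deg N\geq N_0:=8rm'+1$.

\begin{theorem}\label{thm:height}
Let $K$ be of type (F) or (C) and let all $c_i$ be separable. Let $\E$ be a shtuka with level structure, bounded by $D$, with slopes in $[2\gamma,m_1]$. Then
\[h\bigl(V(\E)\bigr)\leq A'B.\]
\end{theorem}

\begin{proof}
By lemma \ref{lem:separable}a) the slopes of all descendants lie in $[2\gamma-4\delta^3,m_1]$. So theorem \ref{thm:contraction} gives a $\nu$ such that $\E_\nu^\natural=\E_\nu(jP)$ is generated in height $H=80(rm)^3B$. Here $-m_1\leq j\leq4\delta^3$. By lemma \ref{lem:separable}b),
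\[\F:=\E((j+db)P)=\E_\nu^\natural(dbP)+(\tau^d\E_\nu^\natural)(dbP-D').\]
The first summand is generated in height $H$, since $L_{db}$ has no base points. The lattice $\tau^d\E_\nu^\natural$ is generated in height $q^dH$. The bundle $\OO(dbP-D')$ is generated by the products $\eta_0\,\sigma(\eta_1)\cdots\sigma^{d-1}(\eta_{d-1})$ with $\eta_i$ as in \eqref{eq:eta}, and these have height at most $q^dh(D)$.

Hence $\F$ is generated in height $q^d(H+B)$. Both $\mu_{\max}(\F)$ and $|j+db|$ are at most $m'$. Lemma \ref{lem:twist}, with $m'$ in place of $m$, now gives the assertion.
\end{proof}

\subsection{Reductive groups}\label{subsec:G}

Let $G$ and $\X$ be as in main theorem 2, and choose a closed embedding $\rho:G\to GL_r$ over $\Fq$. As $\X$ is of finite type, there are integers $a$, $m_0$, $m_1$ such that for every field-valued point $\mathscr{G}$ of $\X$ the shtuka
\[\E=(\rho_*\mathscr{G})(m_0P)\]
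is bounded by $D=a\sum_i[c_i]$ and has slopes in $[2\gamma,m_1]$. These integers determine $N_0$ and $A'$.

We have $H^1(\E)=0$ and $H^0(\E(-N))=0$. So over $\X_N$ the spaces $H^0(\E)$ form a vector bundle, which $\psi$ embeds as a subbundle of $\V\otimes\OO$. This defines a morphism
\[\Psi:\X_N\to\Gr(\V),\qquad\mathscr{G}\mapsto V(\E),\]
where $\Gr(\V)$ is the Grassmannian of subspaces of all dimensions.

\begin{lemma}\label{lem:fibers}
There is an integer $n_0$ such that, for every field $K$, at most $n_0$ points of $\X_N(K)$ have given characteristic places and a given image under $\Psi$.
\end{lemma}

\begin{proof}
By lemma \ref{lem:reconstruct} these data determine $\F=\rho_*\mathscr{G}$ as a shtuka with level structure. As $G$ is reductive, $GL_r/G$ is affine \cite{Ri}. So it admits an equivariant closed embedding into a finite-dimensional representation $U$ of $GL_r$ over $\Fq$. The reduction $\mathscr{G}$ of $\F$ to $G$ is then given by a global section of the associated bundle $U(\F)$. This section is fixed by $\tau$, because $\varphi$ preserves the reduction. It determines $\mathscr{G}$ as a subtorsor, and the Frobenius and level structure of $\mathscr{G}$ are the restrictions of those of $\F$. By lemma \ref{lem:invariants} there are at most $q^{h^0(U(\F))}$ possibilities, and $h^0(U(\F))$ is bounded on $\X$.
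\end{proof}

\begin{proof}[Proof of main theorem 2a) and b)]
In case (F), theorem \ref{thm:height} and lemma \ref{lem:heights}e) leave finitely many possibilities for $\Psi(x)$. So a) follows from lemma \ref{lem:fibers}. In case (C) we have
\[B=4g+(2\gamma+1)a\sum\nolimits_i\deg c_i,\]
so b) holds with $A=A'\cdot\max(4,(2\gamma+1)a)$.
\end{proof}

\subsection{A uniform bound on the number of points}

Over an algebraically closed constant field, a height bound leaves open the possibility of continuous families of points. We exclude them by applying the finiteness in case (F) to the function field of a surface.

Let $Y\subset C^n\times\Gr(\V)$ be the image of $\X_N$ under the characteristic places and $\Psi$. It is constructible. For $c\in C^n(K)$ let $Y_c(K)$ be the set of all $V\in\Gr(\V)(K)$ such that the image of $(c,V)$ lies in $Y$. Each such $V$ equals $V(\E)$ for a shtuka $\E$ over an extension of $K$, with the bounds of section \ref{subsec:G}. By lemma \ref{lem:reconstruct} this shtuka is already defined over $K$. So for separable $c_i$, theorem \ref{thm:height} applies to all of $Y_c(K)$. In particular $Y_c(K)$ is then finite in case (F).

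\begin{proof}[Proof of main theorem 2c)]
Fix $g$ and the degrees of the $c_i$. By the theory of Hilbert schemes, there is a family $\mathcal{S}\to Q$ of curves with separable maps to $C$, having these invariants, such that $Q$ is of finite type over $\Fq$ and every $(S,c)$ as in b) occurs as a geometric fiber. The scheme of morphisms $f$ from the fibers of $\mathcal{S}\to Q$ to $\Gr(\V)$ of degree at most $A(g+\sum_i\deg c_i)$ is of finite type over $Q$. Let $\mathcal{M}$ be the subset of those $f$ for which $(c,f)$ maps the generic point of the fiber into $Y$. It is constructible by \cite[9.5.3]{EGA}.

By b) and lemma \ref{lem:fibers}, it suffices to bound the cardinality of the geometric fibers of $\mathcal{M}\to Q$. Since $\mathcal{M}$ is a finite union of schemes of finite type, it is enough to show that these fibers are finite.

Suppose that one of them has positive dimension. By constructibility, so does the fiber over some closed point of $Q$. We then find a finite field $k$, a pair $(S,c)$ over $k$, a geometrically integral $k$-curve $T$, and a morphism
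\[f:S\times_kT\to\Gr(\V)\]
which defines a non-constant family of elements of $\mathcal{M}$. Put $K=k(S\times T)$. The $c_i$ are separable as $K$-points of $C$, so $Y_c(K)$ is finite.

Let $F_T$ be the Frobenius endomorphism of $T$ over $k$. Since $c$ depends only on the first factor, all the maps $f\circ(\mathrm{id}\times F_T^j)$ with $j\geq0$ define elements of $Y_c(K)$. So two of them coincide. Then the image of $T$ in the scheme of morphisms $S\to\Gr(\V)$ consists of points at which two different powers of Frobenius agree. There are only finitely many such points of bounded degree as maps. Hence the family is constant, a contradiction.
\end{proof}

We end with two questions which the method leaves open.

\begin{problem}
For arbitrary $G$ and arbitrary characteristic places, theorem \ref{thm:leaves} applies to $\rho_*\mathscr{G}$ whenever this shtuka is irreducible. If the places are independent, lemma \ref{lem:fibers} then shows that $\X_N$ has finitely many such points over every finitely generated field, separable or not. In a special fiber, however, we obtain finitely many leaves only for $GL_r$, because the descendants of $\rho_*\mathscr{G}$ need not come from $G$-torsors. Is there a descent for $G$-torsors with the contraction property of theorem \ref{thm:contraction}?
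\end{problem}

\begin{problem}
Our constants $N_0$ and $A$ are far from optimal. When the generic fiber is smooth and proper, one would like to know the best coefficient of $2g-2$ in main theorem 2b) for the height attached to the canonical bundle. In Vojta's conjecture in characteristic zero this coefficient is $1+\varepsilon$.
\end{problem}

\begin{thebibliography}{99}

\bibitem{An} G.~W.~Anderson, \emph{An elementary approach to $L$-functions mod $p$}, J. Number Theory 80 (2000).

\bibitem{BST} B.~Bakker, A.~N.~Shankar, J.~Tsimerman, \emph{Finiteness of function field-valued points on exceptional Shimura varieties}, arXiv:2511.18206.

\bibitem{Bl} M.~Blickle, \emph{Minimal $\gamma$-sheaves}, Algebra Number Theory 2 (2008).

\bibitem{Ch} G.~Christol, \emph{Ensembles presque p\'eriodiques $k$-reconnaissables}, Theoret. Comput. Sci. 9 (1979).

\bibitem{DM} H.~Derksen, D.~Masser, \emph{Linear equations over multiplicative groups, recurrences, and mixing I}, Proc. London Math. Soc. 104 (2012).

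\bibitem{Fa} G.~Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983).

\bibitem{GR} H.~Gillet, D.~R\"ossler, \emph{Rational points of varieties with ample cotangent bundle over function fields of positive characteristic}, arXiv:1312.6008.

\bibitem{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie}, Publ. Math. IH\'ES 28 (1966).

\bibitem{HL} D.~Huybrechts, M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, second edition, Cambridge University Press, 2010.

\bibitem{Ka} B.~Kahn, \emph{Sur le groupe des classes d'un sch\'ema arithm\'etique}, Bull. Soc. Math. France 134 (2006).

\bibitem{LH} S.~D.~Li-Huerta, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $z$-adique globale}, arXiv:2602.04978.

\bibitem{Ne} S.~Neupert, \emph{Foliations and the cohomology of moduli spaces of bounded global $G$-shtukas}, arXiv preprint, 2016.

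\bibitem{Pi} R.~Pink, \emph{The isogeny conjecture for $A$-motives}, Invent. Math. 187 (2012).

\bibitem{Ri} R.~W.~Richardson, \emph{Affine coset spaces of reductive algebraic groups}, Bull. London Math. Soc. 9 (1977).

\bibitem{Sa} P.~Samuel, \emph{Compl\'ements \`a un article de Hans Grauert sur la conjecture de Mordell}, Publ. Math. IH\'ES 29 (1966).

\bibitem{Sz} L.~Szpiro, \emph{Propri\'et\'es num\'eriques du faisceau dualisant relatif}, Ast\'erisque 86 (1981).

\bibitem{Va} Y.~Varshavsky, \emph{Moduli spaces of principal $F$-bundles}, Selecta Math. (N.S.) 10 (2004).

\end{thebibliography}

\end{document}
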